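\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\Imm}{\operatorname{Imm}^{2,2}}
\newcommand{\Ei}{\mathsf E_{\mathrm{int}}}
\newcommand{\Eb}{\mathsf E_{\mathrm{bnd}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\area}{area}

\title{Variational Convergence\\ of the Discrete Conformal Willmore Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
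We determine the continuum limit of Bobenko's M\"obius invariant energy of simplicial surfaces in $\R^m$, assuming only that the edge lengths tend to zero. In $\R^3$, the $\Gamma$-limit under uniform convergence is the Willmore energy. In higher codimension, it is the Willmore energy plus half the total absolute normal curvature. Bounded sequences of bounded energy subconverge to integral varifolds with square integrable second fundamental form. Embedded almost minimizers whose handles do not collapse subconverge to smooth Willmore minimizers in Hausdorff distance.
\end{abstract}

\section{Introduction}

The \emph{Willmore energy} plays the role for surfaces that the Euler--Bernoulli energy plays for curves. For a closed connected surface $\Sigma$ and an immersion $f\colon\Sigma\to\R^m$ with mean curvature vector $H$, Gauss curvature $K$, and area element $\omega_f$, it is given by
\[
\cW(f):=\int_\Sigma\big(|H|^2-K\big)\,\omega_f .
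\]
The \emph{Willmore problem} asks for its minimizers. For orientable $\Sigma$ and $m=3$, minimizers exist \cite{Si,BK} and are embedded \cite{LY,Ku}. For tori, the minimum is $2\pi^2$, attained exactly by the M\"obius images of the Clifford torus \cite{MN}.

A \emph{simplicial surface} consists of a triangulation of $\Sigma$ and a continuous map $P\colon\Sigma\to\R^m$ that takes each face affinely onto a nondegenerate triangle. Folds and self-intersections are allowed. Lengths, angles, and areas are measured in $\R^m$, and $h(P)$ denotes the largest edge length. Bobenko \cite{Bo05} introduced the \emph{discrete conformal Willmore energy}
\[
W(P):=\sum_{e\in\mathsf E}\beta_e-\pi\,|\mathsf V| .
\]
Here $\mathsf V$ and $\mathsf E$ are the sets of vertices and edges, and $\beta_e\in[0,\pi]$ is the angle between the coherently oriented circumcircles of the two faces at $e$. Like $\cW$, this energy is nonnegative and M\"obius invariant. It is a basic example of a structure preserving discretization, and it is used in geometry processing; see \cite{Bo08,BS,KPSS}.

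For curves, Scholtes, Schumacher, and Wardetzky \cite{SSW} proved that almost minimizers of the turning angle energy converge to Euler elasticae on arbitrary fine partitions. For surfaces, the available results restrict the mesh considerably (Table~\ref{tab}). Bobenko \cite{Bo08} considered inscribed meshes that are asymptotically lattices. He found that the limit of $W$ depends on the lattice, is at least $\cW$, and equals $\cW$ for curvature line nets.

Closest to the present work is that of Gladbach and Olbermann \cite{GO}. They proved $\Gamma$-convergence for a version of the hinge energy of \cite{GHDS} and remarked that their proof adapts to $W$. Their surfaces lie in $\R^3$, have quasi-uniform Delaunay meshes with angles bounded below, and are uniformly Lipschitz graphs over a fixed smooth surface. They left open whether there is a convergence theorem in a topology, such as that of varifolds, in which the energy itself provides compactness \cite[Remark~1.2(i)]{GO}. An energy with additional edge variables is treated for shape regular graphs in \cite{DGO}. On the negative side, Chen et al.\ \cite{CY} showed that unrestricted minimization of $W$ does not solve the Willmore problem.

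\begin{table}[ht]
\centering\small
\begin{tabular}{c|l|l|l|c}
 & energy & meshes & convergence & space\\\hline
\cite{Bo08} & $W$ & inscribed near-lattices & consistency & $\R^3$\\
\cite{GO} & hinge, $W$ & quasi-uniform, Delaunay & $\Gamma$, Lipschitz graphs & $\R^3$\\
\cite{DGO} & edge directors & shape regular & $\Gamma$, Lipschitz graphs & $\R^3$\\
here & $W$ & arbitrary & $\Gamma$ in $C^0$, varifold compactness & $\R^m$
\end{tabular}
\caption{Convergence results for Willmore energies of simplicial surfaces.}\label{tab}
\end{table}

The difficulty is that $W$ does not penalize bad triangles. Every convex polyhedron inscribed in a sphere has energy zero, however thin its faces are. A minimizing sequence thus has no reason to respect any of the above restrictions. Nearly collinear triangles, in turn, can have arbitrary normals and huge circumcircles, and for them the Taylor expansion that links $W$ to curvature is not valid. We replace this expansion by an exact inequality. We then prove that the faces with circumradius larger than $2h$ lie in a region of area $O(h^2)$ and perimeter $O(h)$, with constants controlled by the energy. This is all the mesh regularity that is needed.

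\subsection{Main result}

Let $\Imm(\Sigma;\R^m)$ be the set of all $f\in W^{2,2}\cap W^{1,\infty}$ with $|df(X)|\ge c\,|X|$ almost everywhere for some $c>0$. Let $K^\perp$ be the curvature of the normal bundle (see Section~\ref{sec:smooth}), let $\chi$ be the Euler characteristic of $\Sigma$, and put
\[
\cW^*(f):=\cW(f)+\frac12\int_\Sigma|K^\perp|\,\omega_f .
\]

\begin{theorem}[Convergence Theorem]\label{thm:main}
Let $m\ge3$ and $f\in\Imm(\Sigma;\R^m)$.
\begin{enumerate}
\item If $P_j$ are simplicial surfaces with $h(P_j)\to0$ and $P_j\to f$ uniformly, then
\[
\liminf_{j\to\infty}W(P_j)\ge\cW^*(f).
\]
\item There is such a sequence with $W(P_j)\to\cW^*(f)$.
\end{enumerate}
\end{theorem}

For $m=3$, we have $\cW^*=\cW$. For $m\ge4$, the Willmore energy of $f$ can be recovered from $W$ if and only if the normal bundle of $f$ is flat. For example, the Veronese surface has $\cW=4\pi$ and $\cW^*=6\pi$.

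The second result assumes nothing about the limit. It answers the question from \cite{GO}, also for the hinge energy used there (Remark~\ref{rem:hinge}).

\begin{theorem}[Compactness]\label{thm:compact}
Let $P_j\colon\Sigma\to\R^m$ be simplicial surfaces in a fixed ball, with $h(P_j)\to0$ and $\sup_jW(P_j)<\infty$. Then a subsequence converges, as varifolds, to an integral curvature varifold $V$ whose second fundamental form $A_V$ satisfies
\[
\int\Big(\tfrac14|A_V|^2+\tfrac12|K_V^\perp|\Big)\,d\|V\|\le\liminf_{j\to\infty}W(P_j)+\pi\chi .
\]
If $V\ne0$, then $P_j(\Sigma)\to\spt\|V\|$ in Hausdorff distance along this subsequence.
\end{theorem}

For the Willmore problem, we follow \cite{SSW} in considering almost minimizers within a set that encodes a priori information. Let $\cA(s)$ be the set of \emph{injective} simplicial surfaces in the closed unit ball of $\R^3$ whose systole (the least length of a noncontractible loop) is at least $s$. Neither condition concerns the quality of the mesh.

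\begin{theorem}[Convergence of Almost Minimizers]\label{thm:min}
Let $\Sigma$ be orientable of genus at least one, let $\cW_{\min}$ be the minimum of $\cW$ over smooth immersions $\Sigma\to\R^3$, and let $s>0$.
\begin{enumerate}
\item If $P_j\in\cA(s)$ and $h(P_j)\to0$, then $\liminf_jW(P_j)\ge\cW_{\min}$.
\item If moreover $W(P_j)\to\cW_{\min}$, then a subsequence converges to a smooth embedded minimizer, both as varifolds and in Hausdorff distance.
\item Every smooth minimizer in the unit ball with systole greater than $s$ is such a limit.
\end{enumerate}
\end{theorem}

In particular, for tori and small $s$, the discrete infima tend to $2\pi^2$ under refinement, and almost minimizers subconverge to M\"obius images of the Clifford torus. Injectivity cannot be omitted: the double cover of a fine inscribed convex polyhedron, branched over four well separated vertices, is a torus with $W=4\pi$. Without the bound on the systole, $h\to0$ could be achieved by scaling.

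We deduce these theorems right away from the results of the later sections.

\begin{proof}[Proof of Theorems \ref{thm:main}--\ref{thm:min}]
Write $Q(A)=\frac14|A|^2+\frac12|K^\perp|$. Theorem~\ref{thm:compact} follows from Theorem~\ref{thm:varifold} and Proposition~\ref{prop:hausdorff}, applied to a subsequence that realizes the lower limit.

In Statement~1 of either remaining theorem, we may assume that $W(P_j)\to L<\infty$ and that $P_j$ converges to a varifold $V$ as in Theorem~\ref{thm:varifold}. For Theorem~\ref{thm:main}, Lemma~\ref{lem:degree} gives $\|V_f\|\le\|V\|$, where $V_f$ is the varifold of $f$. For Theorem~\ref{thm:min}, Theorem~\ref{thm:param} provides an $f\in\Imm(\Sigma;\R^3)$ with the same property. In both cases, Lemmas~\ref{lem:density} and~\ref{lem:locality} yield
\begin{equation}\label{eq:chain}
L+\pi\chi\ \ge\ \int Q(A_V)\,d\|V\|\ \ge\ \int_\Sigma Q(A_f)\,\omega_f\ =\ \cW^*(f)+\pi\chi .
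\end{equation}
In the second case, $\cW^*(f)=\cW(f)\ge\cW_{\min}$ by Lemma~\ref{lem:density}. This proves both lower bounds.

Suppose that $L=\cW_{\min}$. Then $f$ minimizes $\cW$ on $\Imm$. Conformal critical points in this class are smooth \cite{Ri08,Ri14}, so $f$ is a smooth minimizer and hence embedded. Equality in \eqref{eq:chain} shows that $A_V=0$ almost everywhere with respect to $\|V\|-\|V_f\|$. Testing the first variation with the position vector gives
\[
\|V\|(\R^3)=-\int\ip{H_V,x}\,d\|V\|=-\int_\Sigma\ip{H_f,f}\,\omega_f=\|V_f\|(\R^3).
\]
Thus $V=V_f$, and Proposition~\ref{prop:hausdorff} gives Hausdorff convergence.

The last statement of Theorem~\ref{thm:min} follows from Theorem~\ref{thm:sampling} and the lower bound. So does the last statement of Theorem~\ref{thm:main} for smooth $f$. Lemma~\ref{lem:density} and a diagonal argument extend it to all $f\in\Imm$.
\end{proof}

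\section{Smooth Setting}\label{sec:smooth}

\subsection{The Limit Energy}

We identify a $2$-plane with its orthogonal projector $\Pi$. Let $A\colon\Pi\times\Pi\to\Pi^\perp$ be symmetric and bilinear. For an orthonormal basis $\tau_1,\tau_2$ of $\Pi$, put $A_{ik}:=A(\tau_i,\tau_k)$ and
\[
H:=\tfrac12(A_{11}+A_{22}),\qquad M_1:=\tfrac12(A_{11}-A_{22}),\qquad M_2:=A_{12}.
\]
Rotating the basis by an angle $t$ rotates the pair $(M_1,M_2)$ by $2t$. Hence there is an \emph{adapted} basis, in which $M_1\perp M_2$ and $a:=|M_1|\ge b:=|M_2|$. The numbers $a$ and $b$ are the semi-axes of the curvature ellipse. The equations of Gauss and Ricci read $K=|H|^2-a^2-b^2$ and $|K^\perp|=2ab$. Therefore,
\begin{equation}\label{eq:Q}
Q(A):=\tfrac14|A|^2+\tfrac12|K^\perp|=\tfrac12|H|^2+\tfrac12(a+b)^2=\big(|H|^2-K+\tfrac12|K^\perp|\big)+\tfrac12K .
\end{equation}
The following approximation argument is standard; compare \cite{KL}.

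\begin{lemma}[Density]\label{lem:density}
Each $f\in\Imm(\Sigma;\R^m)$ is a uniform limit of smooth immersions $f_r$ with $\cW^*(f_r)\to\cW^*(f)$. Moreover, $\int_\Sigma Q(A_f)\,\omega_f=\cW^*(f)+\pi\chi$.
\end{lemma}

\begin{proof}
Mollify $f$ at scale $r$, using charts and a partition of unity. Then $f_r\to f$ uniformly and in $W^{2,2}$, and $df_r$ is bounded. Since $df\in W^{1,2}$ and $\dim\Sigma=2$, Poincar\'e's inequality shows that the mean of $|df-df_r(p)|^2$ over the $r$-disc around $p$ tends to zero uniformly in $p$. So $df_r$ is uniformly nondegenerate for small $r$. All integrands involved are continuous in $(df,D^2f)$ with quadratic growth in $D^2f$, so their integrals converge. The identity follows from \eqref{eq:Q} and the Gauss--Bonnet theorem for $f_r$.
\end{proof}

\subsection{Curvature Varifolds}

A \emph{varifold} $V$ is a Radon measure on the space of pairs $(x,\Pi)$, and $\|V\|$ is its projection to $\R^m$. A Lipschitz map $f$ on $\Sigma$ induces an integral varifold $V_f$ with $\|V_f\|=f_*\omega_f$. All our varifolds have compact support.

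Following Hutchinson \cite{Hu}, an integral varifold is a \emph{curvature varifold} if there is an integrable field $A=A_V$ of forms as above such that
\begin{equation}\label{eq:hutch}
\int\Big(\Pi\nabla_x\psi+\psi\,\tr A+\sum_{i,k}D_\Pi\psi\,[A_{ik}\otimes\tau_k+\tau_k\otimes A_{ik}]\,\tau_i\Big)\,dV=0
\end{equation}
for all smooth $\psi\colon\R^m\times\R^{m\times m}\to\R$. We use three known facts.
\begin{enumerate}
\item[(V1)] Integral varifolds in a fixed ball with bounded mass and bounded total first variation $\|\delta V\|(\R^m)$ subconverge to an integral varifold. Each integral varifold satisfies $\|V\|(\R^m)^{1/2}\le C_0\|\delta V\|(\R^m)$, with a constant $C_0=C_0(m)\ge1$ \cite[6.4, 7.1]{Al}.
\item[(V2)] The tangent plane of a curvature varifold is approximately differentiable $\|V\|$-almost everywhere. Its derivative in direction $\tau_i$ is $\sum_k(A_{ik}\otimes\tau_k+\tau_k\otimes A_{ik})$ \cite[Section~5]{Ma}.
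\item[(V3)] The multiplicity of a curvature varifold with $A_V\in L^2$ is at most $\frac1{4\pi}\int|H|^2\,d\|V\|$ \cite[Appendix]{KS}.
\end{enumerate}

\begin{lemma}[Locality]\label{lem:locality}
If $f\in\Imm$ and $V$ is a curvature varifold with $\|V_f\|\le\|V\|$, then $A_V\circ f=A_f$ almost everywhere.
\end{lemma}

\begin{proof}
By the Lusin property of Sobolev functions, almost all of $\Sigma$ is covered by countably many measurable sets $U$ on each of which $f$, $df$, and $D^2f$ agree with the corresponding data of a local $C^2$ embedding. Almost everywhere on $f(U)$, the tangent plane of $V$ is that of the $C^2$ surface. So the approximate derivatives of these planes agree almost everywhere on $f(U)$, and (V2) applies.
\end{proof}

\begin{lemma}[No Loss of Area]\label{lem:degree}
Suppose that $P_j\to f\in\Imm$ uniformly and that $V_{P_j}$ converges to an integral varifold $V$. Then $\|V_f\|\le\|V\|$.
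\end{lemma}

\begin{proof}
For $\cH^2$-almost every $y\in f(\Sigma)$, the preimage consists of finitely many points $p_1,\dots,p_k$, at each of which $f$ has an injective differential. Fix $\eta\in(0,1)$. In charts, let $D_i:=\{p_i+z:|df(p_i)z|\le r\}$. For small $r$, these discs are disjoint, and $|P_j(p_i+z)-y-df(p_i)z|<\eta r$ on $D_i$ for large $j$.

Thus $P_j(D_i)$ lies in $\bar B_{(1+\eta)r}(y)$. By degree theory, its projection to the tangent plane covers a disc of radius $(1-\eta)r$. Hence $\|V\|(\bar B_{(1+\eta)r}(y))\ge k\pi(1-\eta)^2r^2$, and the density of $V$ at $y$ is at least $k$.
\end{proof}

\section{Discrete Setting}\label{sec:discrete}

\paragraph{Notation}
A face $F\in\mathsf F$ has area $|F|$, plane $\Pi_F$, circumcenter $o$, and circumradius $R$. An edge $e$ has length $\ell=\ell_e$ and midpoint $x_e$. For $e\subset F$, let $\alpha$ be the angle of $F$ opposite to $e$, let $\nu$ be the outer unit conormal, and put $d:=\frac\ell2\cot\alpha$. Then
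\[
\ell=2R\sin\alpha,\qquad x_e-o=d\,\nu,\qquad|d|\le R .
\]
The divergence theorem for the field $x-o$ gives the familiar identity
\begin{equation}\label{eq:triangle}
\sum_{e\subset F}\ell\,d\;\nu\otimes\nu=|F|\,\Pi_F .
\end{equation}
We label the two faces at each edge arbitrarily by $F_-$ and $F_+$, mark their data accordingly, and define
\[
\sigma_e:=|\nu_-+\nu_+|,\qquad\delta_e:=d_-+d_+,\qquad\gamma_e:=\pi-\alpha_--\alpha_+ .
\]
So $\sigma_e=2\sin(\theta_e/2)$, where $\theta_e$ is the bending angle. The Delaunay condition would be $\gamma_e\ge0$.

\subsection{Edge Energies}

We define the \emph{edge energy}, the \emph{edge weight}, and the total energy by
\[
\eps_e:=\beta_e-\gamma_e,\qquad w_e:=\ell_e\delta_e+4R_-R_+\eps_e,\qquad E(P):=\sum_e\eps_e .
\]
Since $\sum_e\gamma_e=\pi(|\mathsf E|-|\mathsf F|)$, we have $E(P)=W(P)+\pi\chi$.

\begin{lemma}[Edge Inequalities]\label{lem:edge}
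Every edge satisfies
\[
\eps_e\ge\max(0,-2\gamma_e),\qquad w_e\ge0,\qquad\ell_e^2\sigma_e^2\le4\,\eps_ew_e .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the unit direction of $e$. Consider the arc over $e$ of the circumcircle of $F_\pm$ that avoids the third vertex. Its initial tangent is $t_\pm=\cos\alpha_\pm\,\tau+\sin\alpha_\pm\,\nu_\pm$, and $\beta$ is the angle between $t_-$ and $-t_+$. Hence, as in \cite{Bo08},
\begin{equation}\label{eq:cos}
\cos\beta=\cos\gamma-\tfrac12\sigma^2\sin\alpha_-\sin\alpha_+ .
\end{equation}
This shows $\beta\ge|\gamma|$, which is the first claim. Taylor's theorem gives $\cos\gamma-\cos\beta\le\eps\sin\gamma+\frac12\eps^2$. We multiply by $2\ell^2/(\sin\alpha_-\sin\alpha_+)=8R_-R_+$ and obtain
\[
\ell^2\sigma^2\le2\eps\ell^2(\cot\alpha_-+\cot\alpha_+)+4R_-R_+\eps^2\le4\eps w .
\]
If $\eps>0$, this implies $w\ge0$. If $\eps=0$, then $\gamma\ge0$, and so $w=\ell\delta\ge0$.
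\end{proof}

\subsection{Discrete Regularity}

\begin{theorem}[Automatic Mesh Regularity]\label{thm:regularity}
Let $P$ be any simplicial surface, $h=h(P)$, and $E=E(P)$. Its faces can be divided into \emph{good} and \emph{bad} ones such that:
\begin{enumerate}
\item Each good face has circumradius at most $2h$.
\item The bad faces have total area at most $h^2E$.
\item The edges between a good and a bad face have total length at most $6hE$.
\item The bad faces are covered by finitely many sets whose diameters sum to at most $3hE$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $r\in[h,2h]$, call a face bad if $R>r$. All angles of a bad face have sine less than $\frac12$. So one angle $\alpha_3$ exceeds $\frac{5\pi}6$, and the other two, $\alpha_1$ and $\alpha_2$, are less than $\frac\pi6$. The face thus has one \emph{long} edge of length $\ell_3$ and two \emph{short} edges of lengths $\ell_1,\ell_2$.

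If the long edge of a bad face $F$ is a short edge of a bad face $F'$, we call $F$ a \emph{child} of $F'$. Each face has at most one parent, whose long edge is strictly longer. So the bad faces form a forest. Let $L(r)$ be the sum of $\ell_3$ over all its roots.

\emph{Step 1: choice of $r$.} Let $e$ be the long edge of a root, say $F_-$. If $F_+$ is bad, then $e$ is also its long edge, and $\eps_e\ge-2\gamma_e>4$. Such an edge contributes at most $2h\le\frac12h\eps_e$ to $L(r)$.

Otherwise, $R_+\le r<R_-$. Since $\alpha_-=\pi-\arcsin\frac\ell{2R_-}$ and $\alpha_+\ge\arcsin\frac\ell{2R_+}$, we have
\[
\eps_e\ge-2\gamma_e\ge\ell\Big(\frac1{R_+}-\frac1{R_-}\Big)=\ell\int_{R_+}^{R_-}\frac{dt}{t^2}.
\]
The total length $L'(r)$ of the edges of this second kind therefore satisfies $\int_h^{2h}L'(r)\,r^{-2}\,dr\le E$. We fix an $r$ with $L'(r)\le2hE$. Then $L:=L(r)\le\frac52hE$.

\emph{Step 2: two inequalities for a bad face.} Put $\lambda(\ell):=2r\arcsin\frac\ell{2r}$, so that $\ell\le\lambda(\ell)\le\frac\pi3\ell$ for $\ell\le h$. For $i=1,2$, write $\ell_i=2r\sin t_i$ with $t_i\in(0,\frac\pi6]$. Since $R>r$, we have $\alpha_i<t_i$, and so
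\[
\ell_3=\ell_1\cos\alpha_2+\ell_2\cos\alpha_1\ge2r\sin(t_1+t_2).
\]
Together with the law of cosines, $\ell_3^2-\ell_1^2-\ell_2^2=-4|F|\cot\alpha_3$, this yields
\begin{equation}\label{eq:tree}
\lambda(\ell_3)\ge\lambda(\ell_1)+\lambda(\ell_2),\qquad\ell_3^2\ge\ell_1^2+\ell_2^2+4\sqrt3\,|F| .
\end{equation}

\emph{Step 3: summation over the trees.} The second inequality in \eqref{eq:tree} telescopes over each tree. So the bad area is at most $hL/(4\sqrt3)\le h^2E$.

Next, start with the long edge of a root, and successively replace the long edge of each face of its tree by the two short edges. By \eqref{eq:tree}, the resulting edge path is at most $\frac\pi3$ times as long as the initial edge. It visits all vertices of the tree, so its length bounds the diameter of the tree. This proves Statement~4. An edge between a good and a bad face either is the long edge of a root or lies on one of these paths. So these edges have total length at most $(1+\frac\pi3)L\le6hE$.
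\end{proof}

From now on, $G$ denotes the set of good faces. We write $\Ei$ and $\Eb$ for the sets of edges with two good faces and with exactly one good face, respectively.

\begin{proposition}[A Priori Estimates]\label{prop:apriori}
Let $P(\Sigma)\subset\bar B_D(0)$, and denote the sides of each face by $\ell_1\le\ell_2\le\ell_3$. With a universal constant $C$,
\[
\area(P)+\sum_{\Ei}w_e+\sum_{\mathsf F}\ell_1\ell_2\le CD^2E,\qquad\sum_{\Ei}\ell_e\sigma_e\le CDE,\qquad\sum_{\Ei}\ell_e\sigma_e^2\le ChE .
\]
\end{proposition}

\begin{proof}
Put $S:=\sum_{\Ei}w_e$. The trace of \eqref{eq:triangle} and Theorem~\ref{thm:regularity} give $|S-2\area(G)|\le Ch^2E$. Lemma~\ref{lem:edge} and the Cauchy--Schwarz inequality give $\sum_{\Ei}\ell\sigma\le2\sqrt{ES}$. The divergence theorem for the position vector on the good faces gives
\[
2\area(G)\le D\Big(\sum_{\Ei}\ell\sigma+\sum_{\Eb}\ell\Big).
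\]
Since $h\le2D$, we get $S\le2D\sqrt{ES}+CD^2E$. This bounds $S$, the area, and $\sum\ell\sigma$.

On $\Ei$, Lemma~\ref{lem:edge} implies $\ell^2\sigma^2\le16h\ell\eps+64h^2\eps^2$. So $\ell\sigma^2\le80h\eps$ if $\ell\ge h\eps$. Otherwise, $\ell\sigma^2\le4h\eps$, because $\sigma\le2$.

It remains to bound $\sum\ell_1\ell_2$. Put $J_F:=-\sum_i\ell_i^2\cos\alpha_i$. By the law of cosines,
\[
J_F=2\ell_1\ell_2\cos^2\alpha_3-\ell_1^2(\cos\alpha_1+\cos\alpha_3)-\ell_2^2(\cos\alpha_2+\cos\alpha_3).
\]
The first term is at least $2\ell_1\ell_2-4|F|$. For the second, we use $\cos\alpha_1+\cos\alpha_3\le2\sin\frac{\alpha_2}2\le\sqrt2\sin\alpha_2$ and $\ell_1^2\sin\alpha_2\le2|F|$. The third is analogous. Hence $J_F\ge2\ell_1\ell_2-10|F|$. On the other hand,
\[
\sum_FJ_F=-\sum_e\ell_e^2(\cos\alpha_-+\cos\alpha_+)\le h^2\sum_e\max(0,-\gamma_e)\le\tfrac12h^2E .\qedhere
\]
\end{proof}

\section{Reconstruction}\label{sec:reconstruction}

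We first reconstruct a varifold and its curvature from a sequence of simplicial surfaces. For sequences in $\cA(s)$, we then reconstruct a parameterization.

\paragraph{Notation}
Throughout this section, the $P_j$ lie in a fixed ball, $h_j:=h(P_j)\to0$, and $E(P_j)\to E_\infty<\infty$. We pass to subsequences without relabeling. Let $V_j$ be the varifold of the good faces of $P_j$. Its first variation is bounded by the measure
\[
\Lambda_j:=\sum_{\Ei}\sigma_e\,\cH^1|_{P_j(e)}+\sum_{\Eb}\cH^1|_{P_j(e)} .
\]

\subsection{Limit Varifold}

\begin{theorem}[Limit Varifold]\label{thm:varifold}
Along a subsequence, $V_j$ and $V_{P_j}$ converge to an integral curvature varifold $V$ with $\int Q(A_V)\,d\|V\|\le E_\infty$. Moreover, $\Lambda_j\rightharpoonup\xi\,\|V\|$ for some $\xi\in L^2(\|V\|)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:regularity}, Proposition~\ref{prop:apriori}, and (V1), $V_j$ subconverges to an integral varifold $V$. The bad area tends to zero, so $V_{P_j}\to V$ as well.

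\emph{Step 1: edge measures.} For $e\in\Ei$, put $k_e:=-(\nu_-+\nu_+)$. Then $|k_e|=\sigma_e$, and
\begin{equation}\label{eq:jump}
\Pi_+=\Pi_-+k\otimes\nu_-+\nu_-\otimes k+k\otimes k,\qquad\Pi_-k=-\tfrac12\sigma^2\nu_- .
\end{equation}
Consider the compact space of triples $(x,\Pi,\nu)$, where $x$ lies in the closed ball and $\nu$ is a unit vector in $\Pi$. Let $\mu_j$ and $\vec\mu_j$ be the measures that place the masses $w_e$ and $\ell_ek_e$, respectively, at the points $(x_e,\Pi_-,\nu_-)$, $e\in\Ei$. They are bounded, so they subconverge to measures $\mu\ge0$ and $\vec\mu$.

For continuous $\phi$, Lemma~\ref{lem:edge} gives
\[
\Big|\int\ip{\phi,d\vec\mu_j}\Big|^2\le4E(P_j)\int|\phi|^2\,d\mu_j .
\]
Passing to the limit and using the Riesz representation theorem, we find
\begin{equation}\label{eq:kappa}
\vec\mu=\kappa\,\mu\qquad\text{with}\qquad\int|\kappa|^2\,d\mu\le4E_\infty .
\end{equation}
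Since $\sum_{\Ei}\ell\sigma^2\to0$, \eqref{eq:jump} shows that $\Pi\kappa=0$ almost everywhere.

\emph{Step 2: the weights.} We claim that each smooth matrix field $\Psi(x,\Pi)$ satisfies
\begin{equation}\label{eq:weights}
\int\tr(\Psi\Pi)\,dV=\int\ip{\Psi\nu,\nu}\,d\mu .
\end{equation}
Let $x_F$ be the midpoint of a longest edge of $F$. By \eqref{eq:triangle},
\[
\int\tr(\Psi\Pi)\,dV_j=\sum_{F\in G}\sum_{e\subset F}\ell\,d\,\ip{\Psi(x_F,\Pi_F)\nu,\nu}+O(h_j).
\]
The coefficients $\ell d$ can be much larger than $|F|$. However, $|d|\le2h_j$, and the midpoints of the sides $\ell_1$ and $\ell_2$ have distances $\ell_2/2$ and $\ell_1/2$ from $x_F$. So replacing $x_F$ by $x_e$ costs at most $Ch_j\sum\ell_1\ell_2=O(h_j)$.

We now regroup the sum by edges. Those in $\Eb$ contribute $O(h_j^2)$. On $\Ei$, replacing $(\Pi_+,\nu_+)$ by $(\Pi_-,-\nu_-)$ costs at most $Ch_j\sum\ell\sigma=O(h_j)$. The resulting coefficient is $\ell\delta$, and replacing it by $w_e$ costs $O(h_j^2)$. This proves \eqref{eq:weights}.

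By \eqref{eq:weights}, $\mu$ projects to $2V$. So $\mu=2\,V\otimes\rho_{x,\Pi}$ with probability measures $\rho=\rho_{x,\Pi}$ on the unit circle of $\Pi$. Using \eqref{eq:weights} once more, we obtain
\begin{equation}\label{eq:isotropy}
2\int\nu\otimes\nu\,d\rho=\Pi\qquad\text{$V$-almost everywhere.}
\end{equation}

\emph{Step 3: the second fundamental form.} For smooth $\psi$, the divergence theorem on each good face gives
\[
\int\Pi\nabla_x\psi\,dV_j=\sum_{e\in\Ei}\int_{P_j(e)}\big(\psi(x,\Pi_-)\nu_-+\psi(x,\Pi_+)\nu_+\big)\,d\cH^1+O(h_j).
\]
By \eqref{eq:jump}, the integrand equals
\[
-\psi\,k-D_\Pi\psi\,[k\otimes\nu_-+\nu_-\otimes k]\,\nu_-+O(\sigma^2+h_j\sigma),
\]
where $\psi$ and $D_\Pi\psi$ are evaluated at $(x_e,\Pi_-)$. The errors sum to $O(h_j)$ by Proposition~\ref{prop:apriori}. Hence
\[
\int\Pi\nabla_x\psi\,dV+\int\big(\psi\,\kappa+D_\Pi\psi\,[\kappa\otimes\nu+\nu\otimes\kappa]\,\nu\big)\,d\mu=0 .
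\]
This is \eqref{eq:hutch} for the symmetric, normal valued form
\[
A_V(X,Y):=2\int\ip{X,\nu}\ip{Y,\nu}\,\kappa\,d\rho .
\]

\emph{Step 4: the sharp bound.} In a basis adapted to $A_V$, write $\nu=\cos t\,\tau_1+\sin t\,\tau_2$. Then
\[
H=\int\kappa\,d\rho,\qquad M_1=\int\kappa\cos2t\,d\rho,\qquad M_2=\int\kappa\sin2t\,d\rho .
\]
By \eqref{eq:isotropy}, $\cos2t$ and $\sin2t$ have mean zero. Put $n_i:=M_i/|M_i|$, with $n_i:=0$ if $M_i=0$. Since $n_1\perp n_2$,
\[
a+b=\int\ip{\kappa-H,\ n_1\cos2t+n_2\sin2t}\,d\rho\le\Big(\int|\kappa-H|^2\,d\rho\Big)^{1/2}.
\]
(The same inequality underlies the bound for qubit state estimation in \cite{GM}.) By \eqref{eq:Q}, we get $Q(A_V)\le\frac12\int|\kappa|^2d\rho$. Now \eqref{eq:kappa} gives $\int Q(A_V)\,d\|V\|\le E_\infty$.

Finally, let $\Lambda$ be a weak limit of $\Lambda_j$. As in Step~1, $|\int\phi\,d\Lambda|^2\le8E_\infty\int\phi^2\,d\|V\|$ for continuous $\phi$. This gives the last claim.
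\end{proof}

\subsection{Hausdorff Convergence}

Varifold convergence does not see thin tentacles. We exclude them by adapting the argument behind Topping's diameter estimate \cite{To}.

\begin{proposition}\label{prop:hausdorff}
If $V\neq0$ in Theorem~\ref{thm:varifold}, then $P_j(\Sigma)\to\spt\|V\|$ in Hausdorff distance.
\end{proposition}

\begin{proof}
Each point of $\spt\|V\|$ is a limit of points of $P_j(\Sigma)$. Suppose that, along a subsequence, some $x\notin\spt\|V\|$ is such a limit too. Choose $r$ such that $B:=\bar B_{3r}(x)$ misses the support. By Theorem~\ref{thm:varifold}, $\|V_j\|(B)\to0$ and $\Lambda_j(B)\to0$.

Let $y\in\bar B_{2r}(x)$ be an interior point of a good face. Put $M(t):=\|V_j\|(B_t(y))$ and $c:=1/(4C_0)$. By (V1) and the coarea formula,
\[
M(t)^{1/2}\le C_0\big(M'(t)+\Lambda_j(B_t(y))\big)\qquad\text{for almost all $t$.}
\]
Assume that $\Lambda_j(B_t(y))\le c^2t$ for all $t\le r$. Then $(M^{1/2})'\ge\frac32c$ wherever $M^{1/2}\ge ct$. Since $M\ge\pi t^2$ for small $t$, it follows that $M(r)\ge c^2r^2$. This is impossible for large $j$.

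So each such $y$ is the center of a ball with radius $t\le r$ and $\Lambda_j(B_t(y))>c^2t$. By the Vitali covering lemma, all these points are covered by balls whose diameters sum to at most $C\Lambda_j(B)$.

For large $j$, the connected set $P_j(\Sigma)$ meets $\partial B_t(x)$ for every $t\in[r,2r]$. With finitely many exceptions $t$, it does so in an interior point of a face. Applying the $1$-Lipschitz map $y\mapsto|y-x|$ and Statement~4 of Theorem~\ref{thm:regularity}, we obtain $r\le C\Lambda_j(B)+3h_jE(P_j)\to0$, a contradiction.
\end{proof}

\subsection{Limit Parameterization}

\begin{theorem}[Limit Parameterization]\label{thm:param}
In Theorem~\ref{thm:varifold}, suppose that $\Sigma$ is orientable of genus at least one and that $P_j\in\cA(s)$. Then there is an $f\in\Imm(\Sigma;\R^3)$, conformal with respect to a smooth metric, such that $\|V_f\|\le\|V\|$.
\end{theorem}

\begin{proof}
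\emph{Step 1: the conformal structure.} The flat cone metric of $P_j$ defines a conformal structure \cite{Tr}. Let $g_j$ be the hyperbolic metric, or the flat metric of unit area, in this class. Consider a conformal copy of the cylinder $(\R/\mathbb Z)\times(0,M)$ in $(\Sigma,g_j)$ whose circles are noncontractible. By the Cauchy--Schwarz inequality, its image has area at least $s^2M$.

The areas are bounded by Proposition~\ref{prop:apriori}. So the injectivity radii of $g_j$ are bounded below, by the collar lemma or, for tori, directly. By Mumford's compactness theorem \cite{Mu}, we can reparameterize $P_j$ to maps $f_j$ for which $g_j\to g$ smoothly. The metric induced by $f_j$ is $\ee^{2u_j}g_j$, where
\[
-\Delta_{g_j}u_j=\mathcal K_j-K_{g_j}
\]
and the measure $\mathcal K_j$ places the angle defect $K_v$ at each vertex $v$. For local computations, we use conformal coordinates for $g_j$ that converge smoothly, and we absorb the smooth conformal factor into $u_j$.

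\emph{Step 2: the conformal factor.} At each vertex, $\sum_{e\ni v}\gamma_e=2\pi-K_v$. Moreover, $\sum_{e\ni v}\beta_e\ge2\pi$, by Fenchel's theorem for the link inverted at $v$ \cite{Bo05,Bo08}. Hence $K_v\le\sum_{e\ni v}\eps_e$. Since $\sum_vK_v=2\pi\chi$, we get
\[
|\mathcal K_j|(\Sigma)\le4E(P_j)-2\pi\chi .
\]
Let $\bar u_j$ be the mean of $u_j$. By elliptic theory for measure data, $u_j-\bar u_j$ subconverges in $W^{1,3/2}$ and almost everywhere.

Let $Z$ be the finite set of atoms of mass at least $1$ of a weak limit of $|\mathcal K_j|$. Near any other point, $u_j-\bar u_j$ is the sum of an $L^1$-bounded harmonic function and the logarithmic potential of a measure of total variation at most $1$. Since $12<4\pi$, the Brezis--Merle inequality \cite{BM} bounds $\ee^{u_j-\bar u_j}$ in $L^{12}_{\rm loc}(\Sigma\setminus Z)$. So it converges in $L^8_{\rm loc}(\Sigma\setminus Z)$ to a positive function.

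By Step~1, the image of a fixed compact noncontractible annulus in $\Sigma\setminus Z$ has area bounded above and away from zero. Hence $\bar u_j$ is bounded. We conclude that $f_j\rightharpoonup f$ in $W^{1,2}(\Sigma)$ and that, locally on $\Sigma\setminus Z$,
\[
\ee^{u_j}\to\ee^u\ \text{in }L^8,\qquad\nabla\ee^{u_j}\to\nabla\ee^u\ \text{in }L^1,\qquad f_j\to f\ \text{uniformly and weakly in }W^{1,8}.
\]
In particular, $f_*(\ee^{2u}dx)\le\|V\|$.

\emph{Step 3: the Gauss map.} Let $n_j$ be the unit normal of $f_j$. Let $N_j$ equal $n_j$ on good faces and $0$ on bad faces. Then
\begin{equation}\label{eq:BV}
\big|D(\ee^{u_j}N_j)-N_j\otimes\nabla\ee^{u_j}\,dx\big|=\lambda_j,\qquad\text{where }(f_j)_*\lambda_j=\Lambda_j .
\end{equation}
Indeed, $\ee^{u_j}$ converts coordinate length into length in $\R^3$. The vertices do not contribute because $\ee^{u_j}\in L^2$.

So $\ee^{u_j}N_j$ is bounded in $BV_{\rm loc}(\Sigma\setminus Z)$. Since the bad area tends to zero, $N_j$ and $n_j$ subconverge almost everywhere to the same unit vector field $n$. Weak continuity of Jacobians gives $\partial_1f\times\partial_2f=\ee^{2u}n$, while $|\partial_if|\le\ee^u$. Hence $f$ is weakly conformal, with factor $\ee^u$ and normal $n$.

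Let $\lambda$ be a weak limit of $\lambda_j$. The multiplicity $\vartheta$ of $V$ is bounded by (V3). For compact $U\subset\Sigma\setminus Z$, uniform convergence, Theorem~\ref{thm:varifold}, and the area formula for $W^{1,8}$ maps give
\[
\lambda(U)\le\int_{f(U)}\xi\vartheta\,d\cH^2\le\int_U\zeta\,\ee^u\,dx,\qquad\zeta:=(\sup\vartheta)\,(\xi\circ f)\,\ee^u .
\]
Here $\zeta\in L^2(\Sigma)$, because $f_*(\ee^{2u}dx)\le\|V\|$. Passing to the limit in \eqref{eq:BV}, we see that $Y:=\ee^un$ lies in $W^{1,1}_{\rm loc}(\Sigma\setminus Z)$ and that $|\nabla Y-n\otimes\nabla\ee^u|\le\zeta\ee^u$. For $t>0$, this implies
\[
\Big|\nabla\frac Y{\ee^u+t}\Big|\le\zeta+\frac{t\,\ee^u}{(\ee^u+t)^2}\,|\nabla u| .
\]
Letting $t\to0$, we get $|\nabla n|\le\zeta$. Points are removable for bounded $W^{1,2}$ maps, so $n\in W^{1,2}(\Sigma)$.

\emph{Step 4: no branch points.} By Lemma~\ref{lem:conformal}, $f\in W^{2,2}\cap W^{1,\infty}(\Sigma)$, and $f\in\Imm$ unless it has a branch point. Suppose it has one, of multiplicity $k\ge2$. On a suitable small annulus around this point that avoids $Z$, a rescaling of $f$ is as close as we wish to $z\mapsto(z^k,0)$. The same then holds for the injective maps $f_j$ with large $j$. This contradicts Lemma~\ref{lem:branch}.
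\end{proof}

\section{Sampling}\label{sec:sampling}

We first find lattices that are almost optimal for a given second fundamental form. We then join patches of such lattices to a triangulation of $\Sigma$. Throughout, $f$ is a smooth immersion.

\subsection{Optimal Lattices}

For an acute triangle $F$ in the plane $\Pi$ with edge vectors $v_1+v_2+v_3=0$, and for $\{i,k,l\}=\{1,2,3\}$, define
\begin{equation}\label{eq:q}
\kappa_i:=\frac{A(v_k,v_l)}{\ip{v_k,v_l}},\qquad p_i:=\frac{|v_i|^2\,|\ip{v_k,v_l}|}{8|F|^2},\qquad q(A,F):=\frac12\sum_{i=1}^3p_i|\kappa_i|^2 .
\end{equation}
The number $q(A,F)$ does not depend on the size of $F$. It will turn out to be the energy per area of the lattice generated by $F$. In codimension one, this energy was computed in \cite{Bo08}.

\begin{lemma}\label{lem:lattice}
Let $c_0\in(\frac12,1)$. For each $A$, there is an isosceles triangle $F$ whose apex angle has cosine $c\in[\frac12,c_0]$ and which satisfies $q(A,F)\le Q(A)/c_0$.
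\end{lemma}

\begin{proof}
In an adapted basis, take $v_1=(2x,0)$ and $v_{2,3}=(-x,\pm y)$, where $2x^2=1-c$ and $2y^2=1+c$. Then
\[
p_1=\frac c{1+c},\quad p_{2,3}=\frac1{2(1+c)},\qquad\kappa_1=H-\frac{M_1}c,\quad\kappa_{2,3}=H+M_1\pm\frac yxM_2 .
\]
All mixed terms cancel in \eqref{eq:q}, and we obtain
\[
2q=|H|^2+\frac{a^2}c+\frac{b^2}{1-c}.
\]
If $a=0$, any $c$ will do. Otherwise, take $c:=\min(c_0,\frac a{a+b})$. Then $a^2/c\le a(a+b)/c_0$ and $b^2/(1-c)\le b(a+b)$, and \eqref{eq:Q} gives the claim.
\end{proof}

\subsection{Joining the Lattices}

Let $g_0$ be a metric of constant curvature that is conformal to the metric of $f$. The standard conformal models provide \emph{round charts}, in which small $g_0$-discs are Euclidean discs. We normalize each chart to be isometric at its center. Their transition maps are M\"obius transformations, so circles (including lines) and their intersection angles do not depend on the chart. In this subsection, distances refer to $g_0$.

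Fix $c_0\in(\frac12,1)$ and $\eta>0$. In a round chart centered at $p$, consider the triangles with centroid $p$ whose shape and direction are given by Lemma~\ref{lem:lattice} for $A_f(p)$. If such a triangle $T$ is small enough, the chart is $2$-bi-Lipschitz near $T$, and
\begin{equation}\label{eq:patch}
q(A_f,df\,T)\le Q(A_f)/c_0+\eta\qquad\text{at every point of }T .
\end{equation}
By Vitali's covering theorem, finitely many disjoint closed triangles of this kind cover $\Sigma$ up to area $\eta$. We call them \emph{patches}. For small $h$, we subdivide each patch regularly into congruent \emph{lattice triangles} whose diameter in the chart lies in $[h/2,h]$.

As in \cite{GO}, the gaps are filled by a protected Delaunay triangulation, an idea due to Boissonnat, Dyer, and Ghosh \cite{BDG}.

\begin{proposition}\label{prop:mesh}
There are $c_1,C>0$, depending only on $g_0$ and $c_0$, with the following property. For small $h$, there is a triangulation of $\Sigma$ in which the vertices of every lattice triangle span a face, and:
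\begin{enumerate}
\item All edge lengths lie in $[c_1h,10h]$.
\item For the Euclidean triangles spanned by the faces in round charts, all angles and all $\gamma_e$ are at least $c_1$.
\item All but $(C\eta+o(1))h^{-2}$ edges lie between two lattice triangles, as $h\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ initially be the set of all lattice vertices. It is $c_1h$-separated for a suitable $c_1$. As long as some $y\in\Sigma$ has distance greater than $5h$ from $X$, we add to $X$ a point of $B_h(y)$. We choose it at distance at least $\tau h$ from every circle through three points of $X\cap B_{22h}(y)$. By separation, the number of these circles is bounded, so an area comparison shows that this is possible for some $\tau=\tau(g_0,c_0)>0$. Each new point has distance greater than $4h$ from all earlier ones. So the process ends with a separated, $5h$-dense set $X$.

Consider the Delaunay decomposition of $(\Sigma,g_0)$ with vertex set $X$. Its cells are inscribed in the discs that have no point of $X$ inside and at least three on the boundary. These discs have radius at most $5h$.

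The lattice triangles are acute, so their closed circumdiscs contain no further point of the same lattice. They contain no added point and, for small $h$, no point of another patch. So each lattice triangle spans a cell. Conversely, a cell with three vertices in one patch is a lattice triangle. Indeed, in the chart, the convex hulls of the vertices of distinct cells have disjoint interiors, and the lattice triangles cover the convex patch.

Now take four vertices from one cell or from two adjacent cells. Their mutual distances are at most $20h$. If all four are lattice vertices, they lie in one patch. Otherwise, the one added last has distance at least $\tau h$ from the circle through the others. It follows that all cells are triangles. The bounds on sides and circumradii bound their angles from below.

The Delaunay property gives $\gamma_e\ge0$, with equality only if the four vertices are concircular. Between two lattice triangles, $\gamma_e$ is bounded below in terms of $c_0$. At all other edges, the configurations of four vertices, rescaled by $1/h$, lie in a compact set of configurations that are not concircular. So $\gamma_e\ge c_1$ after decreasing $c_1$.

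Finally, the vertices of a face that is not a lattice triangle are added points or lie on the boundary of a patch. There are $O(h^{-1})$ of the latter. The $h$-discs around the added points are disjoint and miss the patches, so there are at most $C\eta h^{-2}$ of them. Since the valences are bounded, Statement~3 follows.
\end{proof}

\subsection{Sampling Theorem}

\begin{theorem}[Sampling]\label{thm:sampling}
For each smooth immersion $f$, there are simplicial surfaces $P_j$ with vertices on $f(\Sigma)$ such that $h(P_j)\to0$, $P_j\to f$ uniformly, and $\limsup_jW(P_j)\le\cW^*(f)$. If $f$ is an embedding, then the $P_j$ are injective, their systoles converge to that of $f$, and $V_{P_j}\to V_f$.
\end{theorem}

\begin{proof}
Let $P$ interpolate $f$ on the triangulation from Proposition~\ref{prop:mesh}. The constants below depend only on $f$ and $c_0$. In round charts, $df$ is a similarity. So the angles of $P$ differ by $O(h)$ from those in the chart, and $\sigma_e=O(h)$. In particular, $\sin\gamma_e$ is bounded below, and \eqref{eq:cos} gives
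\begin{equation}\label{eq:expansion}
\eps_e=\frac{\sigma_e^2\sin\alpha_-\sin\alpha_+}{2\sin\gamma_e}+O(h^4)=\frac{\ell_e\sigma_e^2}{4\delta_e}+O(h^4)\le Ch^2 .
\end{equation}

Two adjacent lattice triangles form a parallelogram in the chart. Let $[z,z']$ be their common edge $e$, and let $z_\pm$ be the other vertices. Let $F$ be the image of one of the triangles under $df$, with edge vectors $v_i,v_k,v_l$, where $v_i$ corresponds to $e$. Taylor's theorem shows that the vector
\[
f(z_+)+f(z_-)-f(z)-f(z')
\]
is $O(h^2)$, and that its component normal to $F_-$ is $-A_f(v_k,v_l)+O(h^3)$. The length of this component is $\sin\theta_e$ times the height of $F_+$ over $e$. Hence
\[
\sigma_e=\frac{|v_i|\,|A_f(v_k,v_l)|}{2|F|}+O(h^2),\qquad\delta_e=\frac{|v_i|\,|\ip{v_k,v_l}|}{2|F|}+O(h^2).
\]
By \eqref{eq:q} and \eqref{eq:expansion}, $\eps_e=|F|\,p_i|\kappa_i|^2+O(h^3)$. If we split each edge energy equally between the two faces, an interior lattice triangle receives $|F|\,q(A_f,F)+O(h^3)$. For the remaining edges, we use \eqref{eq:expansion} and Statement~3 of Proposition~\ref{prop:mesh}. With \eqref{eq:patch}, we obtain
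\[
\limsup_{h\to0}E(P)\le\frac1{c_0}\int_\Sigma Q(A_f)\,\omega_f+C\eta .
\]
We let $\eta\to0$, then $c_0\to1$, and take a diagonal sequence. Lemma~\ref{lem:density} gives the energy bound.

Let $f$ be an embedding, and let $\operatorname{pr}$ be the nearest point projection onto $f(\Sigma)$. Parameterize each vertex star of $P$ by its Euclidean triangles in a round chart. There, $f^{-1}\circ\operatorname{pr}\circ P$ is continuous and piecewise smooth, with differential $\mathrm{id}+O(h)$. So this map is a local homeomorphism of $\Sigma$. It is homotopic to the identity, hence a homeomorphism. Thus $P$ is injective. Moreover, $\operatorname{pr}$ changes lengths by a factor $1+O(h)$ and tangent planes by $O(h)$. The remaining claims follow if $h$ decreases fast enough along the diagonal sequence.
\end{proof}

\begin{remark}[Hinge Energy]\label{rem:hinge}
The energy of \cite{GO} is $4\sum_e\eps_e'$, where $\eps_e':=\ell_e\sigma_e^2/(4L_e)$ and $L_e:=|o_--o_+|$, with $\eps_e':=0$ if $\sigma_e=0$. It is the direct analogue of the turning angle energy in \cite{SSW}. Suppose that $\gamma_e\ge0$ on all edges. The identity $L_e^2=\delta_e^2-d_-d_+\sigma_e^2$ implies $L_e^2\le\delta_eL_e+R_-R_+\sigma_e^2$. So Lemma~\ref{lem:edge} holds with $\eps'$ in place of $\eps$, and so does \eqref{eq:expansion}. The proofs of Theorems~\ref{thm:main} and~\ref{thm:compact} use no other property of $\eps$. Both theorems therefore hold for $\sum_e\eps_e'-\pi\chi$ on the class of Delaunay meshes.
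\end{remark}

\appendix

\section{Weakly Conformal Maps}

For completeness, we include the following application of H\'elein's moving frame method \cite{He}; compare \cite{KL}. Let $D\subset\mathbb C$ be a disc around $0$.

\begin{lemma}\label{lem:conformal}
Let $f\in W^{1,2}(D;\R^3)$ and $n\in W^{1,2}(D;\mathbb S^2)$ satisfy $\partial_1f\perp n$ and $\partial_2f=n\times\partial_1f\ne0$ almost everywhere. Then $f\in W^{2,2}\cap W^{1,\infty}$ near $0$, and $|df|$ is comparable to $|z|^{k-1}$ there for some integer $k\ge1$. Along a sequence $r\to0$, the maps $r^{-k}(f(rz)-f(0))$ converge locally uniformly to $(z^k,0)$, up to a similarity of $\R^3$.
\end{lemma}

If $k\ge2$, we call $0$ a \emph{branch point} of multiplicity $k$.

\begin{proof}
Shrink $D$ so that $\int|\nabla n|^2<8\pi/3$. By \cite[Lemmas 5.1.4 and 4.1.3]{He}, there is an orthonormal frame $e_1,e_2\in W^{1,2}$ with $e_1\times e_2=n$ for which $\ip{de_1,e_2}$ is coclosed. Write $\ip{de_1,e_2}=*dv$. Then $\Delta v$ is a sum of Jacobians of $W^{1,2}$ functions, so $v$ is continuous by Wente's lemma \cite[Section 3.1]{He}.

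By conformality, $\ip{df,e_1}+i\ip{df,e_2}=\Phi\,dz$ with $\Phi\in L^2$. From $d(df)=0$, we get $d(\Phi\,dz)=-i\,{*dv}\wedge\Phi\,dz$, that is, $\partial_{\bar z}\Phi=\Phi\,\partial_{\bar z}v$ in distributions. Since $v\in W^{1,2}\cap C^0$, we may test with smooth compactly supported multiples of $\ee^{-v}$. So $\phi:=\ee^{-v}\Phi$ is holomorphic and not identically zero, and
\[
df=\ee^v\operatorname{Re}\big(\phi\,(e_1-ie_2)\,dz\big).
\]
This proves the first claims, where $k-1$ is the order of $\phi$ at $0$. The rescaled maps are locally uniformly Lipschitz. The rescaled frames have locally vanishing Dirichlet energy, so they subconverge in $L^2_{\rm loc}$ to a constant frame. This proves the last claim.
\end{proof}

\section{Branch Points and Embeddings}

\begin{lemma}\label{lem:branch}
Let $k\ge2$. No continuous injective map $\varphi\colon\{\frac12\le|z|\le2\}\to\mathbb C\times\R$ is uniformly $\eta$-close to $z\mapsto(z^k,0)$ if $\eta=\eta(k)>0$ is small enough.
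\end{lemma}

\begin{proof}
Suppose that $\varphi$ is such a map. Put $\zeta:=\ee^{2\pi i/k}$ and $U:=\{\frac34\le|z|\le\frac54\}$. Fix $r<\frac14$ such that the $k$-th power is injective on $\bar B_r(\zeta z)$ for all $z\in U$. In particular, $z\notin\bar B_r(\zeta z)$. For $z\in U$, define
\[
\Gamma_z(y,t):=\varphi(\zeta z+y)-\varphi(z)+(0,t),\qquad|y|\le r,\quad|t|\le1 .
\]
For small $\eta$, this map has no zero on the boundary of the cylinder. It has degree $1$, like the nearby map $((\zeta z+y)^k-z^k,t)$. By injectivity of $\varphi$, it has no zero with $t=0$. So its degrees $d_+$ and $d_-$ on the halves $t>0$ and $t<0$ are defined. They do not depend on $z\in U$, and $d_++d_-=1$.

The preimage under $\varphi$ of the line $\{1\}\times\R$ is compact and contained in $U$. It is nonempty by degree theory. Choose $z$ in it with $\varphi(z)$ highest. Then every zero of $\Gamma_z$ has $t\ge0$, so $d_-=0$. Choosing $\varphi(z)$ lowest gives $d_+=0$, a contradiction.
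\end{proof}

\end{document}
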